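\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\Om}{\Omega}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\co}{co}

\title[From Langevin dynamics to dislocation glide]{From the Langevin dynamics of a lattice to the motion of screw dislocations along glide directions}
\author{Claude}
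\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the discrete-to-continuum derivations of screw dislocation dynamics in \cite{ADGP1,ADGP3,H}, a rule for moving the defects is part of the model. We remove this postulate. All the atoms of an anti-plane lattice model with piecewise quadratic periodic interactions evolve by the Langevin equation, with or without inertia. We identify the limit motion of finitely many dislocations, up to the first collision, as the lattice spacing $\e$ tends to zero and the inverse temperature satisfies $\beta\gg|\log\e|$.

The outcome depends on $\beta\e$. If $\beta\e\to0$, it is the gradient flow of the renormalised energy. If $\beta\e$ has a finite positive limit, it is an explicit nonlinear mobility law. If $\beta\e\to\infty$, the dislocations follow the glide directions according to the maximal dissipation criterion of Cermelli and Gurtin.
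\end{abstract}

\maketitle

\section*{Introduction}

We study how the motion of straight screw dislocations arises from the thermal motion of the atoms of a crystal.

In anti-plane lattice models \cite{AO,ADGP1}, a screw dislocation is a topological singularity of a scalar displacement. As the lattice spacing $\e$ tends to zero, the singularities interact through the renormalised energy $W$. The gradient flow of the lattice energy does not move them, because they are trapped in local minima \cite{ADGP1,HO}. Alicandro, De Luca, Garroni and Ponsiglione overcame this pinning by a minimising movement scheme in which displacing a dislocation has a prescribed cost. With a Euclidean cost they obtained the gradient flow of $W$ \cite{ADGP1}. With a crystalline cost, built from the glide directions, they obtained in \cite{ADGP2,ADGP3} the \emph{maximal dissipation criterion} of Cermelli and Gurtin \cite{CG}: each dislocation moves along the glide direction on which the force $-\nabla W$ has the largest component (see also \cite{BFLM}).

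Hudson \cite{H} modelled thermal activation by a Markov jump process for the positions of the dislocations. He computed the energy barriers of the lattice model, inserted them in the Arrhenius formula, and proved a large deviation principle which leads to a nonlinear mobility law. In all these works, as in the stochastic models of \cite{HMP,HJM}, the rule by which a defect moves is assumed. It has remained open whether any of the resulting laws follows from an equation of motion for the atoms.

Here we answer this question for the prototypical potential $\frac12\dist^2(\cdot,\Z)$ of \cite{ADGP3,H}, on the triangular, square and honeycomb lattices. Every atom obeys Newton's law with friction and thermal noise at inverse temperature $\beta$, or its overdamped version. Neither dislocations nor glide directions appear in the equation. Assuming only that $\beta\gg|\log\e|$, we prove that no new dislocations are created, and we find the limit motion of the existing ones until they approach each other or the boundary (Theorem \ref{main}). There are three regimes. If $\beta\e\to0$, the limit is the gradient flow of $W$ found in \cite{ADGP1}. If $\beta\e\to b\in(0,\infty)$, it is a nonlinear law of the type found in \cite{H}. In both cases the time scale is explicit, including its prefactor. If $\beta\e\to\infty$, the paths satisfy the maximal dissipation criterion, for a crystalline norm determined by the lattice. For one dislocation they are, up to a change of time, solutions of the differential inclusion of \cite{ADGP3}. For several, only the most heavily loaded dislocations move. To our knowledge this is the first derivation of these laws from an atomistic dynamics.

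The main step is a coupling of the atomistic process with a reversible jump process, valid for exponentially many jumps (Theorem \ref{coupling}). It justifies a kinetic Monte Carlo description like the one postulated in \cite{H}. The Eyring--Kramers law is known in fixed dimension \cite{BEGK,LRS} and, uniformly in the dimension, for some bistable systems \cite{BBM}; the thermodynamic limit of the harmonic rate formula for point defects is studied in \cite{BDO}. These results do not apply here. There are about $\e^{-2}$ atoms, their total thermal energy may far exceed the barriers, and at least $\e^{-1}$ consecutive transitions must be controlled.

We cut time into blocks that are much longer than the relaxation time of the crystal and much shorter than the waiting time of a jump. Within a block, every unwanted event is bounded by a one-time or two-time Gaussian probability, so we never need to follow a trajectory down from a saddle. A second difficulty arises when $\beta\e\to0$. The drift then comes from a relative bias of order $\beta\e$ in the jump rates, which may be smaller than the error in their asymptotics. We therefore define the rates so that detailed balance holds exactly, and absorb the error in a weighted energy estimate.

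\section{The discrete model}

In this section we describe the lattice, its energy and its dynamics. The formalism is that of \cite{AO,ADGP3,H}.

\subsection{The lattice and the reference configuration}
Let $q\in\{3,4,6\}$ and let $\T$ be the regular tiling of the plane by closed $q$-gons, scaled so that the centres of neighbouring tiles are at distance one. Its vertices are the atoms and its edges are the bonds. We identify a tile with its centre. Let $\E$ be the set of the $q$ vectors joining a fixed tile to its neighbours. If $q=4,6$, then $\E=-\E$ and all tiles give the same set. If $q=3$, neighbouring tiles give $\E$ and $-\E$. In all cases
\begin{equation}\label{iso}
\sum_{e\in\E}e=0,\qquad\sum_{e\in\E}e\otimes e=\frac q2\,I.
\end{equation}

Let $\Om\subset\R^2$ be a bounded, simply connected Lipschitz domain. We denote by $\Om^2_\e$ the set of tiles of $\e\T$ that can be joined to a fixed point of $\Om$ by a chain of neighbouring tiles contained in $\Om$. Their edges form the set $\Om_\e^1$ and their vertices the set $\Om_\e^0$. We put $N:=\#\Om^0_\e\le C\e^{-2}$. Every compact subset of $\Om$ is covered by $\Om_\e^2$ for small $\e$, and every tile enclosed by a cycle of bonds of $\Om^1_\e$ belongs to $\Om^2_\e$.

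\subsection{Discrete strains and dislocations}
We orient the bonds arbitrarily. For $u:\Om^0_\e\to\R$, let $Du:\Om^1_\e\to\R$ be the difference of $u$ along each bond. For $\alpha:\Om_\e^1\to\R$, let $\curl\alpha:\Om_\e^2\to\R$ be the counter-clockwise circulation of $\alpha$ around each tile. Norms, scalar products and adjoints are the unweighted Euclidean ones. By the last property of $\Om_\e^2$, the kernel of $\curl$ is the range of $D$.

The operator $\curl\curl^*$ is minus the graph Laplacian on the tiles, with zero values outside $\Om^2_\e$. We call its inverse $G_\e$. Then
\[
\Pi:=I-\curl^*G_\e\curl
\]
is the orthogonal projection onto the range of $D$.

The \emph{elastic strain} $\alpha(u)$ of a displacement $u$ is the representative of $Du$ modulo $\Z$ with values in $(-\frac12,\frac12]$. The \emph{dislocation measure} is
\[
\mu(u):=\sum_{T\in\Om^2_\e}(\curl\alpha(u))(T)\,\delta_T .
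\]
It has integer weights, and we identify it with $\curl\alpha(u)$.

\subsection{The energy and the Langevin dynamics}
The energy is
\[
F_\e(u):=\frac12\sum_{\ell\in\Om_\e^1}\dist^2((Du)_\ell,\Z)=\frac12|\alpha(u)|^2,
\]
with no boundary condition. Its gradient is $D^*\alpha(u)$ almost everywhere. Fix a mass $m\ge0$, and let $\mathsf B_t$ be a standard Brownian motion in $\R^{\Om^0_\e}$. The atoms move according to
\begin{equation}\label{langevin}
\begin{aligned}
&\ud u_t=p_t\ud t,\quad m\ud p_t=-\big(p_t+D^*\alpha(u_t)\big)\ud t+\sqrt{2/\beta}\ud\mathsf B_t&&\text{if }m>0,\\
&\ud u_t=-D^*\alpha(u_t)\ud t+\sqrt{2/\beta}\ud\mathsf B_t&&\text{if }m=0.
\end{aligned}
\end{equation}
The force is bounded, so by Girsanov's theorem there is a weak solution, unique in law. When $m=0$, all references to the velocity $p$ are to be ignored.

We assume throughout that $\beta=\beta_\e$ satisfies
\begin{equation}\label{cold}
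\beta/|\log\e|\to\infty\qquad\text{as }\e\to0.
\end{equation}
Thus any power of $\e^{-1}$ or $\beta$ is $e^{o(\beta)}$. We shall use the constants
\begin{equation}\label{constants}
R:=1-\frac2q,\qquad B:=\frac R8,\qquad
k_\e:=e^{-\beta B}\cdot\begin{cases}\sqrt{\beta/(8\pi R)}&\text{if }m=0,\\ 1/(\pi\sqrt{2mR})&\text{if }m>0.\end{cases}
\end{equation}
It will turn out that $B$ is the energy barrier for one jump of an unloaded dislocation, and $k_\e$ is the rate of that jump.

\section{Renormalised energy and energy barriers}

This section describes the energy landscape near a configuration of well separated dislocations. We fix $M\ge1$ and signs $d_1,\dots,d_M\in\{-1,1\}$. For $x\in\Om^M$ and $\rho>0$ we set $\mu_x:=\sum_id_i\delta_{x_i}$ and
\[
K_\rho:=\{x\in\Om^M:\ |x_i-x_k|\ge\rho\text{ for }i\ne k,\ \dist(x_i,\partial\Om)\ge\rho\},\qquad K^\e_\rho:=K_\rho\cap(\Om_\e^2)^M.
\]
We write $y\sim x$ if $y$ is obtained from $x$ by moving one $x_i$ to a neighbouring tile. All asymptotic estimates refer to $\e\to0$ and are uniform for $x\in K^\e_\rho$, for each fixed $\rho$.

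\subsection{Renormalised energy}
Let $G(x,y)=-\frac1{2\pi}\log|x-y|+H(x,y)$ be the Dirichlet Green function of $\Om$, and let $\lambda_q:=\tan(\pi/q)$. The renormalised energy and the force on the $i$-th dislocation are
\[
W(x):=\frac{\lambda_q}2\Big(\sum_{i\ne k}d_id_kG(x_i,x_k)+\sum_iH(x_i,x_i)\Big),\qquad j_i(x):=-\nabla_{x_i}W(x).
\]
Up to a constant factor, $W$ is the isotropic renormalised energy of \cite{BBH,ADGP3}.

We use two standard facts about discrete harmonic functions on the graph of tiles, which is isoradial.
\begin{itemize}
\item[(G1)] The graph Laplacian on $\e\T$ has a symmetric fundamental solution $a_\e$, invariant under the symmetries of the tiling, such that $a_\e(\e T,\e T')-a_1(T,T')$ is constant and
\[
a_\e(T,T')=\frac{\lambda_q}{2\pi}\log|T-T'|+O\Big(\frac{\e^2}{|T-T'|^2}\Big)\qquad\text{for }T\neq T'.
\]
By symmetry, $a_\e(T,T')-a_\e(T,T)=1/q$ for neighbouring tiles.
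\item[(G2)] The function $H_\e:=G_\e+a_\e$ is discrete harmonic in each variable. We have $H_\e(T,T')-\lambda_qH(T,T')\to0$ uniformly for $T\in\Om^2_\e$ and $T'$ in a compact subset of $\Om$. If both variables stay in a compact set, the differences of $H_\e$ between neighbouring tiles equal those of $\lambda_qH$ up to $o(\e)$, and the mixed differences in the two variables are $O(\e^2)$.
\end{itemize}
For (G1) see \cite[Theorem 2.5]{CS}. The uniform convergence in (G2) is the convergence of the discrete Dirichlet problem, which holds up to the boundary by Donsker's theorem and the exterior cone condition. The statements on differences follow from the interior gradient estimate, applied in each variable, and from the $C^1$ convergence of discrete harmonic functions \cite[Corollary 2.9 and Section 3]{CS}.

\subsection{Wells and gates}
Let $V$ be the space of functions on $\Om^0_\e$ with zero mean. For $x\in K^\e_\rho$ we set
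\[
\alpha^x:=\curl^*G_\e\mu_x,\qquad\F_\e(x):=\tfrac12|\alpha^x|^2=\tfrac12\la\mu_x,G_\e\mu_x\ra .
\]
Note that $D^*\alpha^x=0$. If $\mu(u)=\mu_x$, there is a unique $v\in V$ such that
\begin{equation}\label{chart}
\alpha(u)=\alpha^x+Dv,\qquad\text{and then}\qquad F_\e(u)=\F_\e(x)+\tfrac12|Dv|^2 .
\end{equation}

A \emph{directed bond} $f$ is a bond with one of its two directions. Let $1_f$ be the indicator function of the bond, multiplied by the corresponding sign, and write $\alpha_f:=\la\alpha,1_f\ra$. We set
\[
R_f:=|\Pi1_f|^2,\qquad n_f:=\frac{\Pi1_f}{\sqrt{R_f}},\qquad g_f(x):=\frac{\frac12-\alpha^x_f}{\sqrt{R_f}} .
\]
Testing $1_f$ against the gradient of the indicator of an endpoint gives $\frac16\le R_f\le1$. The \emph{well} of $x$ is the convex set
\[
C_x:=\{v\in V:\ (\alpha^x+Dv)_f<\tfrac12\ \ \forall f\}=\{v\in V:\ \la n_f,Dv\ra<g_f(x)\ \ \forall f\}.
\]
Since $\mu_x$ is the curl of an integer field, each $v\in C_x$ comes from a displacement through \eqref{chart}.

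If $y\sim x$, there is a unique directed bond $f$, the common side of the two tiles involved, with $\curl1_f=\mu_x-\mu_y$. We call it the \emph{gate} of $x$ leading to $y$. We have
\begin{equation}\label{gate}
\alpha^y=\alpha^x-1_f+\Pi1_f,\qquad\Delta(x,y):=\F_\e(y)-\F_\e(x)=\tfrac12(1-R_f)-\alpha^x_f .
\end{equation}

The description of equilibria by Green functions and the barrier asymptotics in (i)--(ii) below are essentially due to Hudson \cite{H}, for convex lattice polygons. We need in addition that all other ways out of a well are more expensive.

\begin{proposition}\label{landscape}
There is $c_0=c_0(q)>0$ such that the following holds for small $\e$.
\begin{itemize}
\item[(i)] If $y$ is obtained by moving $x_i$ to $x_i+\e e$, then $\Delta(x,y)=-\e\,j_i(x)\cdot e+o(\e)$.
\item[(ii)] If $f$ is the gate leading to $y$, then $R_f=R+O(\e^2)$, $\alpha_f^x=\frac1q+O(\e)$, and
\[
\frac{g_f(x)^2}2=\frac{(R_f/2+\Delta(x,y))^2}{2R_f}=B+\frac{\Delta(x,y)}2+O(\e^2).
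\]
\item[(iii)] If $f$ is not a gate of $x$, then $\alpha^x_f\le\frac1q$ and $\frac12g_f(x)^2\ge B+c_0$.
\item[(iv)] If $f\ne f'$ are gates of $x$, then $\la n_f,n_{f'}\ra\le o(1)$.
\end{itemize}
In particular $0\in C_x$, and $\F_\e(x)=\min\{F_\e(u):\mu(u)=\mu_x\}$.
\end{proposition}

\begin{proof}
Up to a constant independent of $x$,
\[
\F_\e(x)=\frac12\sum_{i,k}d_id_kH_\e(x_i,x_k)-\frac12\sum_{i\ne k}d_id_ka_\e(x_i,x_k),
\]
so (i) follows from (G1) and (G2). If a bond separates two tiles $T,T'$ in a compact subset of $\Om$, then
\begin{equation}\label{resistance}
1-R_f=G_\e(T,T)+G_\e(T',T')-2G_\e(T,T')=\tfrac2q+O(\e^2).
\end{equation}
Together with \eqref{gate} and (i), this gives (ii).

To prove (iii), let $T,T'$ be neighbouring tiles of $\T$. The function $a_1(T,\cdot)-a_1(T',\cdot)$ is harmonic off $\{T,T'\}$, tends to zero at infinity, and has modulus $1/q$ at $T$ and $T'$. By the strong maximum principle its modulus at all other tiles is at most some $\theta<1/q$. By symmetry, $\theta$ depends only on $q$.

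Now take any sequence $\e\to0$ of configurations and of directed bonds that are not gates. Along a subsequence, one of two cases occurs. If the distance of $f$ from all the $x_i$, divided by $\e$, tends to infinity, then $\alpha^x_f\to0$ by (G1) and (G2); for boundary bonds we use that $G$ vanishes on $\partial\Om$. Hence $\frac12g_f^2\ge\frac18-o(1)$, and $\frac18>B$. Otherwise $f$ stays within $O(\e)$ of some $x_i$. Then either $f$ is a reversed gate and $\alpha_f^x<0$, or $|\alpha^x_f|\le\theta+o(1)$. By \eqref{resistance},
\[
\frac{g_f^2}2\ge\frac{(1/2-\theta)^2}{2R}-o(1),\qquad\text{and}\qquad\frac{(1/2-\theta)^2}{2R}>\frac{(1/2-1/q)^2}{2R}=B .
\]
This proves (iii).

Finally, distinct gates lie on distinct bonds. If $f$ leads to $y$, then \eqref{gate} gives $\la\Pi1_f,1_{f'}\ra=\alpha^y_{f'}-\alpha^x_{f'}$. Here $\alpha^x_{f'}=\frac1q+o(1)$, while $\alpha^y_{f'}\le\frac1q+o(1)$ by (ii) and (iii) applied to $y$. This proves (iv).
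\end{proof}

\section{Thermally activated jumps}

In this section we study two auxiliary processes. The first describes the dynamics inside a well, and the second the passage through one gate. Both solve \eqref{langevin} on $V$, with $F_\e$ replaced by another potential. If $m>0$, every measure on $V$ is tacitly multiplied by the Gaussian probability for $p\in V$ with density proportional to $e^{-\beta m|p|^2/2}$. We set
\[
\delta_\e:=\beta^{-1/4},\qquad t_*:=N^2\beta^2=e^{o(\beta)},
\]
and we write $\zeta$ for any quantity bounded by $e^{-\beta B+o(\beta)}$.

\subsection{The harmonic process}
The \emph{harmonic process} has potential $\frac12|Dv|^2$. Its invariant probability $\gamma$ has density proportional to $e^{-\beta|Dv|^2/2}$. The graph is connected and has degree at most six, so the eigenvalues of $D^*D$ on $V$ lie in $[N^{-2},12]$. Given $x$, we say that $v$ is \emph{near $f$} if $\la n_f,Dv\ra\ge g_f(x)-\delta_\e$.

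\begin{lemma}\label{harmonic}
There is $c_1=c_1(q,m)>0$ such that, for the stationary harmonic process, each of the following events has probability at most $e^{-\beta(B+c_1)+o(\beta)}$:
\begin{itemize}
\item[(i)] $v_0$ is near $f$, where $f$ is not a gate of $x$;
\item[(ii)] $v_0$ is near $f$ and $v_t$ is near $f'$, where $f,f'$ are gates of $x$, $t\ge0$, and either $f\neq f'$ or $t\ge1$.
\end{itemize}
For $f=f'$ and $t\ge t_0>0$, the bound in {\rm(ii)} holds with a constant $c(t_0)>0$ in place of $c_1$. Moreover:
\begin{itemize}
\item[(iii)] if the process starts from a point with $|Dv_0|,|p_0|\le e^\beta$, its law at time $t_*$ is within $e^{-\beta}$ of $\gamma$ in total variation.
\end{itemize}
\end{lemma}

\begin{proof}
Under $\gamma$, the variable $\la n_f,Dv\ra$ is centred Gaussian with variance $1/\beta$. So (i) follows from Proposition \ref{landscape}(iii).

The covariance of $Dv_0$ and $Dv_t$ is $\Gamma_t/\beta$, where $\Gamma_t=\Pi\,c_t(DD^*)$. Here $c_t(\lambda)$ solves $m\ddot c+\dot c+\lambda c=0$ with initial value one and, if $m>0$, initial velocity zero. This function is at most one. It is positive if $4m\lambda\le1$, and otherwise its minimum is $-\exp(-\pi/\sqrt{4m\lambda-1})$. Hence $-(1-c_*)I\le\Gamma_t\le I$ for some $c_*=c_*(m)\in(0,1]$.

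On the event in (ii), the sum $\la n_f,Dv_0\ra+\la n_{f'},Dv_t\ra$ is at least $2\sqrt{2B}-o(1)$. Its variance is $2(1+\la n_f,\Gamma_tn_{f'}\ra)/\beta$. It therefore suffices to bound $\la n_f,\Gamma_tn_{f'}\ra$ away from one. If $f\ne f'$, polarisation and Proposition \ref{landscape}(iv) give
\[
\la n_f,\Gamma_tn_{f'}\ra\le\tfrac14|n_f+n_{f'}|^2+\tfrac{1-c_*}4|n_f-n_{f'}|^2\le1-\tfrac{c_*}2+o(1).
\]
If $f=f'$, the spectral measure of $DD^*$ at $n_f$ is supported in $[0,12]$ and has mean
\begin{equation}\label{mean}
|D^*n_f|^2=2/R_f\ge2 .
\end{equation}
So it gives mass at least $\frac1{11}$ to $[1,12]$. By the strict decay of $m\dot c^2+\lambda c^2$, the supremum of $c_t(\lambda)$ over $\lambda\in[1,12]$ and $t\ge t_0$ is smaller than one. This proves both claims about (ii).

For (iii), we diagonalise $D^*D$. The characteristic roots of the mode $\lambda$ have real part at most $-c\lambda$, and $\lambda t_*\ge\beta^2$. Hence the law at time $t_*$ is Gaussian, and its mean and covariance differ from those of $\gamma$ by at most $e^{-c\beta^2+O(\beta)}$. The covariance of $\gamma$ and its inverse have norm $e^{o(\beta)}$. We conclude by the formula for the relative entropy of two Gaussians and Pinsker's inequality.
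\end{proof}

We now fix the length $h$ of the time blocks:
\[
\kappa:=\tfrac13\min\{c_1,B\},\qquad h:=e^{\kappa\beta}.
\]

\subsection{The two-well process}
Let $f$ be the gate of $x$ leading to $y$, and let $\Delta=\Delta(x,y)$. We define
\[
\xi(v):=(\alpha^x+Dv)_f-\tfrac12,\qquad
U_{xy}:=\{v\in V:\ \xi(v)<1,\ (\alpha^x+Dv)_{f'}<\tfrac12\ \ \forall f'\ne f\}.
\]
In $U_{xy}$, the representative of $\alpha^x+Dv$ modulo $\Z$ is $\alpha^x+Dv$ where $\xi<0$ and $\alpha^x+Dv-1_f$ where $\xi>0$. The dislocation measures are $\mu_x$ and $\mu_y$ respectively, and the energy is $\F_\e(x)+\frac12|Dv|^2-\xi^+$.

The \emph{two-well process} has the potential $\frac12|Dv|^2-\xi^+$ on all of $V$. It preserves the finite measure
\[
\pi_{xy}:=e^{\beta\xi^+}\gamma\ \ge\ \gamma,
\]
and is reversible if $m=0$. (To see this, smooth $\xi^+$ and pass to the limit in the Girsanov density with respect to the harmonic process.) Let $\bP$ be its path measure with initial measure $\pi_{xy}$, and write $\xi_t=\xi(v_t)$. Restricted to paths with $\xi\le0$ throughout a given time interval, $\bP$ agrees on that interval with the law of the stationary harmonic process.

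The construction is symmetric in $x$ and $y$. Indeed, if $D\bar v=\Pi1_f$, then by \eqref{gate}
\[
\alpha^x+Dv-1_f=\alpha^y+D(v-\bar v),\qquad\tfrac12|Dv|^2-\xi=\tfrac12|D(v-\bar v)|^2+\Delta .
\]
Thus exchanging $x$ and $y$ amounts to translating by $\bar v$, changing the sign of $\xi$, and multiplying $\bP$ by $e^{\beta\Delta}=e^{o(\beta)}$. In particular, each of the half-spaces $\{\xi<0\}$ and $\{\xi>0\}$ has measure $e^{o(\beta)}$.

We call the multiples of $1/\beta$ \emph{mesh times}. A path is \emph{calm} if, on each mesh interval that meets $[0,h]$, every $\la n_{f'},Dv_t\ra$ oscillates by at most $\delta_\e$.

\begin{lemma}\label{rare}
The paths that are not calm have measure at most $e^{-\beta}$, both for $\bP$ and for the stationary harmonic process. Moreover,
\begin{align}
&\bP\big(\xi_t=0\text{ for some }t\in[h-t_*,h]\big)\le\zeta,\label{late}\\
&\bP\big(\xi_{t_1}=0\text{ and }v_{t_2}\notin U_{xy}\text{ for some }t_1,t_2\in[0,h]\big)\le\zeta.\label{double}
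\end{align}
\end{lemma}

\begin{proof}
Let $m=0$. By reversibility, the path on $[0,1/\beta]$ read backwards solves the same equation with another Brownian motion $\hat{\mathsf B}$. Subtracting the two equations eliminates the drift, as in \cite{LZ}:
\[
2(v_t-v_0)=\sqrt{2/\beta}\,\big(\mathsf B_t-\hat{\mathsf B}_{1/\beta}+\hat{\mathsf B}_{1/\beta-t}\big).
\]
So a given oscillation exceeds $\delta_\e$ with normalised probability at most $Ce^{-c\beta^{3/2}}$. If $m>0$, the oscillation is at most $\int_0^{1/\beta}|\la n_{f'},Dp_t\ra|\ud t$. At each time $\la n_{f'},Dp_t\ra$ is Gaussian with variance $O(1/\beta)$, and Jensen's inequality for $s\mapsto e^{c\beta s^2}$ gives the same bound. Summing over bonds and mesh intervals proves the first claim. From now on we consider calm paths only.

On $\{\xi\le\delta_\e\}$ we have $\pi_{xy}\le e^{o(\beta)}\gamma$. Hence
\begin{equation}\label{layer}
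\pi_{xy}(|\xi|\le\delta_\e)\le\zeta ,
\end{equation}
and \eqref{late} follows by summing over $e^{o(\beta)}$ mesh times.

For \eqref{double}, we may take $t_1$ to be the zero of $\xi$ closest to $t_2$. By the symmetry between $x$ and $y$, we may assume that $\xi\le0$ between $t_1$ and $t_2$. Then $\la n_{f'},Dv_{t_2}\ra\ge g_{f'}(x)$ for some $f'\ne f$. If there are mesh times strictly between $t_1$ and $t_2$, let $s_1$ and $s_2$ be those closest to $t_1$ and $t_2$; then $\xi<0$ from $s_1$ to $s_2$. Otherwise $t_1$ and $t_2$ lie in one mesh interval, and we let $s_1=s_2$ be one of its endpoints; there $\xi\le\delta_\e$.

In both cases $v_{s_1}$ is near $f$ and $v_{s_2}$ is near $f'$. For given $s_1,s_2,f'$, the measure of these paths is at most $e^{o(\beta)}$ times the corresponding probability for the stationary harmonic process. By Lemma \ref{harmonic}(i)--(ii), the sum over $s_1,s_2,f'$ is at most $h^2e^{-\beta(B+c_1)+o(\beta)}\le\zeta$.
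\end{proof}

\subsection{The jump rates}
We define the rate of the jump from $x$ to $y\sim x$ by
\begin{equation}\label{defrate}
r_\e(x,y):=\frac1h\,\bP(\xi_0<0<\xi_h).
\end{equation}
By stationarity, $\bP(\xi_0<0<\xi_h)=\bP(\xi_h<0<\xi_0)$. The symmetry above therefore gives the exact detailed balance relation
\begin{equation}\label{balance}
r_\e(y,x)=e^{\beta\Delta(x,y)}r_\e(x,y).
\end{equation}
The next result is a version of Kramers' formula for a cusp-shaped barrier \cite{K} if $m=0$, and of Vineyard's formula \cite{V} if $m>0$. Its error is uniform in the number of atoms.

\begin{proposition}\label{rates}
We have $r_\e(x,y)=k_\e A_\e(x,y)\,e^{-\beta\Delta(x,y)/2}$, where
\[
A_\e(x,y)=A_\e(y,x),\qquad\log A_\e(x,y)=o(1)+O(\beta\e^2).
\]
\end{proposition}

\begin{proof}
The symmetry of $A_\e$ is \eqref{balance}. Let $g=g_f(x)$. Under $\gamma$, the variable $\xi$ is Gaussian with mean $-(R_f/2+\Delta)$ and variance $R_f/\beta$. So its density under $\pi_{xy}$ is
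\[
\Theta(s)=\Theta_0\exp\Big(\beta\Big(\frac{|s|}2-\frac{s\Delta}{R_f}-\frac{s^2}{2R_f}\Big)\Big),\qquad\Theta_0:=\sqrt{\frac\beta{2\pi R_f}}\,e^{-\beta g^2/2}.
\]
Set $\bar r:=\Theta_0/2$ if $m=0$. If $m>0$, set $\omega:=\sqrt{2/(mR_f)}$ and $\bar r:=\frac\omega{2\pi}e^{-\beta g^2/2}$. By Proposition \ref{landscape}(ii), it suffices to prove that $r_\e(x,y)=(1+o(1))\bar r$. Note that $\zeta=o(h\bar r)$.

\smallskip
\emph{Step 1: upper bound for $m=0$.} The semigroup $P_t$ of the two-well process is self-adjoint on $L^2(\pi_{xy})$, with Dirichlet form $\mathcal D(\Psi)=\beta^{-1}\int|\nabla\Psi|^2\ud\pi_{xy}$. The quadratic form $\mathcal Q(\Psi):=\la\Psi,(I-P_h)\Psi\ra$ is non-negative, and is bounded by both $\|\Psi\|^2$ and $h\mathcal D(\Psi)$. If $1_+$ is the indicator of $\{\xi>0\}$, then $hr_\e(x,y)=\mathcal Q(1_+)$.

Let $\Psi_0$ be the function of $\xi$ that rises from $0$ to $1$ on $[-\delta_\e,\delta_\e]$ with derivative proportional to $1/\Theta$, and is constant on either side. Since $|\nabla\xi|^2=2$,
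\[
\mathcal D(\Psi_0)=\frac2\beta\Big(\int_{-\delta_\e}^{\delta_\e}\frac{\ud s}{\Theta(s)}\Big)^{-1}=(1+o(1))\frac{\Theta_0}2 .
\]
By \eqref{layer}, $\|\Psi_0-1_+\|^2\le\zeta$. The triangle inequality for $\sqrt{\mathcal Q}$ gives $\mathcal Q(1_+)\le(1+o(1))h\bar r$.

\smallskip
\emph{Step 2: lower bound for $m=0$.} Let $\Psi:=P_{h/2}1_+$. Since $1-e^{-s}\ge se^{-s}$, the spectral theorem gives $r_\e(x,y)\ge\mathcal D(\Psi)$. Let $\Psi_\pm$ be the $\pi_{xy}$-averages of $\Psi$ on $\{\pm\xi>0\}$. Both $\Psi_-$ and $1-\Psi_+$ are at most
\[
e^{o(\beta)}\la1_+,(I-P_{h/2})1_+\ra\le e^{o(\beta)}\mathcal Q(1_+),
\]
which tends to zero by Step 1. On each half-space $\pi_{xy}$ is a Gaussian restricted to a convex set, so the Brascamp--Lieb inequality \cite{BL} gives
\begin{equation}\label{poincare}
\int_{\{\pm\xi>0\}}|\Psi-\Psi_\pm|^2\ud\pi_{xy}\le N^2\mathcal D(\Psi).
\end{equation}

Let $\nu:=\nabla\xi/2$, and write the points of $V$ as $v+s\nu$ with $\xi(v)=0$. If $\gamma_0$ is the law $\gamma$ conditioned on $\xi=0$, then
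\[
\pi_{xy}=\Theta_0\,e^{\beta(|s|/2-\chi(v)s-|D\nu|^2s^2/2)}\,\gamma_0(\mathrm dv)\ud s,\qquad\chi(v):=\la Dv,D\nu\ra-\tfrac12 .
\]
We have $|D\nu|^2\le6$. Under $\gamma_0$, the field $Dv$ has mean $(\frac12+\Delta/R_f)\Pi1_f$, so $\chi$ has mean $\Delta/R_f=o(1)$ and variance at most $6/\beta$. Fix a small $\delta>0$. The set $\Sigma:=\{\xi=0,\ |\chi|\le\delta\}$ satisfies $\gamma_0(\Sigma)\to1$. For $v\in\Sigma$ and $|s|\le\delta$, the exponent above is at least $\beta|s|(\frac12-4\delta)$.

Let $\|\cdot\|_*$ be the $L^2$ norm with respect to $\gamma_0$ on $\Sigma$ and the uniform probability for $s\in[\delta/2,\delta]$. The Cauchy--Schwarz inequality on each segment, with $|\nu|^2=\frac12$, gives
\[
\|\Psi(v+s\nu)-\Psi(v-s\nu)\|_*^2\le\frac2{\beta(\frac12-4\delta)}\cdot\frac1{2\Theta_0}\int|\nabla\Psi|^2\ud\pi_{xy}=\frac{\mathcal D(\Psi)}{(1-8\delta)\bar r}.
\]
On the other hand, \eqref{poincare} and \eqref{cold} give
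\[
\|\Psi(v\pm s\nu)-\Psi_\pm\|_*^2\le\frac{2e^{-\beta\delta/8}}{\delta\,\Theta_0}N^2\mathcal D(\Psi)=o(1)\frac{\mathcal D(\Psi)}{\bar r}.
\]
Since $\Psi_+-\Psi_-\to1$, the triangle inequality yields $\mathcal D(\Psi)\ge(1-8\delta-o(1))\bar r$. As $\delta$ is arbitrary, the case $m=0$ is proved.

\smallskip
\emph{Step 3: a Gaussian estimate for $m>0$.} For the stationary harmonic process, let $Y_t:=\sqrt\beta\la n_f,Dv_t\ra$ and $L:=\sqrt\beta\,g$. We claim that
\begin{equation}\label{excursion}
\PP\Big(\sup_{[0,h]}Y>L\Big)\ge(1-o(1))h\bar r .
\end{equation}
We use the classical comparison with a cosine process (see \cite{LLR}). By \eqref{mean}, the correlation function of $Y$ is $1-\omega^2t^2/2+O(t^3)$, uniformly in $\e$. Given $\delta\in(0,1)$, choose $t_0>0$, independent of $\e$, such that $\omega t_0<1$ and this function is at most $\cos(\omega't)$ on $[0,t_0]$, where $\omega':=(1-\delta)\omega$. Let $Z_1,Z_2$ be independent standard Gaussians. Slepian's inequality gives
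\[
\PP\Big(\sup_{[0,t_0]}Y>L\Big)\ge\PP\Big(\sup_{t\le t_0}(Z_1\cos\omega't+Z_2\sin\omega't)>L\Big)\ge\frac{\omega't_0}{2\pi}e^{-L^2/2}=(1-\delta)t_0\bar r .
\]
The second inequality counts the vectors $(Z_1,Z_2)$ with modulus larger than $L$ and argument in $[0,\omega't_0]$.

Fill $[0,h]$ with intervals of length $t_0$ separated by gaps of length $\delta t_0$. For each pair of intervals, we bound the probability that $Y$ exceeds $L$ in both, using calmness and Lemma \ref{harmonic}(ii). The pairs at distance at least $2$ contribute at most $h^2e^{-\beta(B+c_1)+o(\beta)}+h^2e^{-\beta+o(\beta)}$ in total. The other pairs contribute at most $he^{-\beta(B+c)+o(\beta)}$, with $c>0$ depending on $\delta$. All these terms are $o(h\bar r)$. Bonferroni's inequality gives the lower bound $(\frac{1-\delta}{1+\delta}-o(1))h\bar r$, and \eqref{excursion} follows.

\smallskip
\emph{Step 4: conclusion for $m>0$.} We have
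\[
\bP\Big(\xi_0<0<\sup_{[0,h]}\xi\Big)=\PP\Big(\sup_{[0,h]}Y>L\Big)-\PP(Y_0>L)\ge(1-o(1))h\bar r .
\]
The same bound holds for $-\xi$, because exchanging $x$ and $y$ multiplies both $\bP$ and $\bar r$ by $e^{\beta\Delta}$.

Keep $\e$ fixed, let $\theta=2^{-l}h$, and let $n_\theta$ be the number of sign changes in $\xi_0,\xi_\theta,\dots,\xi_h$. By the above, $\lim_{\theta\to0}\bP(n_\theta\ge1)\ge(2-o(1))h\bar r$. The remainder $\xi_\theta-\xi_0-\theta\dot\xi_0$ has $L^8$ norm $O(\theta^{3/2})$, so its modulus exceeds $\theta^{5/4}$ only on a set of measure $O(\theta^2)$. The velocity $\dot\xi_0=(Dp_0)_f$ is independent of $\xi_0$ and is Gaussian with variance $2/(\beta m)$. Since $\Theta$ is bounded and continuous, we obtain Rice's formula
\[
\int n_\theta\ud\bP=\frac h\theta\,\bP(\xi_0\xi_\theta<0)\longrightarrow h\,\Theta_0\,\mathbb E|\dot\xi_0|=2h\bar r\qquad\text{as }\theta\to0 .
\]
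Finally, $\bP(n_\theta\text{ is odd})=2hr_\e(x,y)$, and every integer $n\ge0$ satisfies
\[
2\cdot1_{\{n\ge1\}}-n\le1_{\{n\text{ odd}\}}\le n .
\]
Integrating and letting $\theta\to0$ gives $(1-o(1))\bar r\le r_\e(x,y)\le\bar r$.
\end{proof}

\section{Asymptotic dynamics}

We can now state and prove the main result. Let $x_0\in\Om^M$ have distinct components, and let $\rho_0$ be the largest $\rho$ such that $x_0\in K_\rho$.

\begin{definition}
Deterministic initial data $(u_0^\e,p_0^\e)$ are \emph{well prepared} for $x_0$ if $\mu(u^\e_0)=\mu_{x_0^\e}$ with $x_0^\e\to x_0$, and
\[
\limsup_{\e\to0}\Big(F_\e(u_0^\e)+\frac m2|p_0^\e|^2-\F_\e(x_0^\e)\Big)<B .
\]
\end{definition}

We next introduce the limit laws. For $b\in(0,\infty)$ and $j\in\R^2$ we set
\[
\sigma_b(j):=\sum_{e\in\E}\exp\Big(\frac b2\,j\cdot e\Big),\qquad J_b(j):=\sum_{e\in\E}e\,\exp\Big(\frac b2\,j\cdot e\Big),
\]
\begin{equation}\label{mobility}
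\mathcal V_b(j):=\frac{\sigma_b(-j)J_b(j)-\sigma_b(j)J_b(-j)}{b\,(\sigma_b(j)+\sigma_b(-j))},\qquad\mathcal V_0(j):=\frac q4\,j .
\end{equation}
For $q=4,6$ this reduces to $\mathcal V_b(j)=\frac1b\sum_{e\in\E}e\,\sinh(\frac b2\,j\cdot e)$.

Let $\phi$ be the crystalline norm with unit ball $\frac12(\co\E-\co\E)$. The vertices of this polygon are the \emph{glide directions}. They are the vectors of $\E$ if $q=4,6$, and they point along the six directions of the bonds if $q=3$. If $\phi^\circ$ is the dual norm, the subdifferential $\partial\phi^\circ(j)$ is the convex hull of the glide directions that have the largest scalar product with $j$. We measure the load on a dislocation by
\[
\psi(j):=\min\Big\{\max_{e\in\E}j\cdot e,\ \max_{e\in-\E}j\cdot e\Big\},
\]
which equals $\phi^\circ(j)$ if $q=4,6$.

\begin{definition}
A Lipschitz curve $z:[0,S]\to K_\rho$ with $z(0)=x_0$ is a \emph{maximal dissipation path} if there are measurable functions $\theta_i\ge0$ with $\sum_i\theta_i=1$ such that, almost everywhere and for every $i$,
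\begin{equation}\label{glide}
\dot z_i\in\theta_i\,\partial\phi^\circ(j_i(z)),\qquad\theta_i=0\quad\text{if }\ \psi(j_i(z))<\max_k\psi(j_k(z)).
\end{equation}
\end{definition}

Such a path has unit speed, $\sum_i\phi(\dot z_i)=1$, wherever $\nabla W(z)\ne0$. We say that a measure is \emph{$\eta$-close to $x$} if it equals $\mu_y$ for some $y$ with $|y-x|<\eta$. In particular, it contains no further dislocations.

\begin{theorem}\label{main}
Let $q\in\{3,4,6\}$ and $m\ge0$. Assume \eqref{cold}, and that $\beta\e\to b\in[0,\infty]$. Let $u_t$ solve \eqref{langevin} with initial data that are well prepared for $x_0$, and let $\eta>0$.
\begin{itemize}
\item[(i)] \emph{(Linear and nonlinear mobility)} Let $b<\infty$, and let $x:[0,\bar t\,]\to\Om^M$ be a solution without collisions of
\begin{equation}\label{ode}
\dot x_i=\mathcal V_b\big(-\nabla_{x_i}W(x)\big),\quad i=1,\dots,M,\qquad x(0)=x_0 .
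\end{equation}
Set $\tau_\e:=(\beta\e^2k_\e)^{-1}$. With probability tending to one, $\mu(u_{\tau_\e t})$ is $\eta$-close to $x(t)$ for every $t\in[0,\bar t\,]$.
\item[(ii)] \emph{(Glide)} Let $b=\infty$, $0<\rho<\rho_0$ and $S>0$. With probability tending to one, there exist a maximal dissipation path $z:[0,S']\to K_\rho$, with $S'=S$ or $z(S')\in\partial K_\rho$, and a continuous increasing function $t:[0,S']\to[0,\infty)$ with $t(0)=0$, such that $\mu(u_{t(s)})$ is $\eta$-close to $z(s)$ for every $s\in[0,S']$.
\end{itemize}
\end{theorem}

For the proof we fix $\rho<\rho_0$; in case (i) we choose it so that $x(t)$ stays in $K_{2\rho}$. Let $X_t$ be the continuous-time Markov chain on $K^\e_{\rho/2}$ that starts from $x_0^\e$ and jumps from $x$ to $y\sim x$ at the rate $r_\e(x,y)$. Let $t_\rho$ be its exit time from $K_\rho$. Theorem \ref{main} follows at once from Theorem \ref{chain}, which identifies the limit of $X$, and Theorem \ref{coupling}, which shows that the dislocations of $u$ follow $X$.

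\subsection{The limit of the jump process}

\begin{theorem}\label{chain}
The conclusions of Theorem \ref{main} hold with $\mu_{X_t}$ in place of $\mu(u_t)$. With probability tending to one, they involve only times $t\le\min\{t_\rho,e^{\beta(B+\kappa/2)}\}$.
\end{theorem}

\begin{proof}
We may assume that $\eta$ is small compared with $\rho$. Write $b_\e:=\beta\e$. In Steps 1 and 2 we speed up time by the factor $\tau_\e=e^{\beta B+o(\beta)}$. By Propositions \ref{rates} and \ref{landscape}(i), the rate of the jump $x_i\to x_i+\e e$ then becomes
\begin{equation}\label{rescaled}
\frac{A_\e(x,y)}{\beta\e^2}\,e^{s(x,y)},\qquad s(x,y):=-\frac\beta2\Delta(x,y)=\frac{b_\e}2\big(j_i(x)\cdot e+o(1)\big).
\end{equation}
Here $A_\e$ is symmetric, and $A_\e\to1$ uniformly if $b<\infty$.

\smallskip
\emph{Step 1: $b=0$.} We use an exponentially weighted $L^2$ estimate, in the spirit of \cite{D}. Let $\Phi(t,x):=e^{-\Lambda t}|x-x(t)|^2$, with $\Lambda>0$ to be chosen. Let $w_t(x)$ be $e^{\beta\Phi(t,x)}$ times the probability that the chain is at $x$ at time $t$ and has not yet left $K_\rho$. Thus $w_t=0$ outside $K_\rho$. The forward equation and the symmetry of $A_\e$ give
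\[
\frac{\mathrm d}{\mathrm dt}\frac12\sum_xw^2=\beta\sum_x\partial_t\Phi\,w^2+\frac\beta{b_\e^2}\sum_{\{x,y\}}A_\e E,\qquad
E:=2ww'\cosh(s+\vartheta)-w^2e^s-w'^2e^{-s}.
\]
The last sum is over unordered pairs $x\sim y$, with $w=w_t(x)$, $w'=w_t(y)$, $s=s(x,y)$ and $\vartheta=\beta(\Phi(t,y)-\Phi(t,x))$. Both $s$ and $\vartheta$ are $O(b_\e)$. Expanding and using $2ww'\le w^2+w'^2$, we find
\[
E\le-(w-w')^2+s\,(w'^2-w^2)+\big(s\vartheta+\tfrac12\vartheta^2+O(b_\e^3)\big)(w^2+w'^2).
\]
Let $s_0(x,y):=-\frac\beta2(W(y)-W(x))$. Then $A_\e s=s_0+o(b_\e)$. This error is absorbed by the first term, because
\[
o(b_\e)\,|w'^2-w^2|\le\tfrac12(w-w')^2+o(b_\e^2)(w^2+w'^2).
\]
Therefore
\[
\sum_{\{x,y\}}A_\e E\le\sum_xw_t(x)^2\sum_{y\sim x}\big(-s_0+s_0\vartheta+\tfrac12\vartheta^2+o(b_\e^2)\big).
\]
By \eqref{iso} and Taylor's formula, $\sum_{y\sim x}s_0=O(\beta\e^2)=o(b_\e^2)$. Applying \eqref{iso} to the other terms as well, we obtain
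\[
\frac{\mathrm d}{\mathrm dt}\frac12\sum_xw^2\le\beta\sum_x\Big(\partial_t\Phi-\frac q4\nabla W\cdot\nabla\Phi+\frac q4|\nabla\Phi|^2+o(1)\Big)w^2 .
\]
Since $\dot x=-\frac q4\nabla W(x)$ and $\nabla W$ is Lipschitz on $K_\rho$, the bracket is at most $(C-\Lambda)\Phi+o(1)$, with $C$ independent of $\Lambda$. We take $\Lambda=C$. As $\Phi(0,x^\e_0)\to0$, it follows that $w_t\le e^{o(\beta)}$ on $[0,\bar t\,]$.

There are $O(\e^{-2M})$ states. So at any given time, the probability that the chain has not left $K_\rho$ and is at distance at least $\eta/2$ from $x(t)$ is at most $e^{-c\eta^2\beta+o(\beta)}$. By \eqref{cold}, this can be summed over a time grid of spacing $\e^5$. The total jump rate is $O(\e^{-2})$, so the probability that some grid interval contains two jumps is $O(\e)$. Hence, with probability tending to one, $|X_t-x(t)|<\eta$ for all $t\le\bar t$ up to and including the exit time. This excludes an exit before $\bar t$.

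\smallskip
\emph{Step 2: $0<b<\infty$.} We stop the chain at time $\bar t$ or when it leaves $K_\rho$. Call $e$ \emph{available} to $i$ if it leads from the tile $X_i$ to a neighbour. Let $N_{i,e}(t)$ be $\e$ times the number of jumps $x_i\to x_i+\e e$ up to time $t$. By \eqref{rescaled}, up to the stopping time,
\[
N_{i,e}(t)-\int_0^t\Big(\frac1b\exp\Big(\frac b2\,j_i(X)\cdot e\Big)+o(1)\Big)1_{\{e\text{ available to }i\}}\ud t'
\]
is a martingale with variance $O(\e)$. By Doob's inequality it tends to zero uniformly, in probability.

Take any sequence of sample paths along which these martingales tend to zero uniformly. Along a subsequence, the stopping times converge, and the paths converge uniformly to a Lipschitz curve. Moreover the indicator that the set available to $i$ is $\E$ converges weakly$^*$ to some $\chi_i$. The limit curve has velocity
\[
b^{-1}\big(\chi_iJ_b(j_i)-(1-\chi_i)J_b(-j_i)\big).
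\]
If $q=4,6$, then $\chi_i=1$. If $q=3$, the jumps of each dislocation alternate between $\E$ and $-\E$, so $\chi_i\sigma_b(j_i)=(1-\chi_i)\sigma_b(-j_i)$. In both cases the velocity is $\mathcal V_b(j_i)$. By uniqueness for \eqref{ode}, the limit coincides with $x$ up to the limit of the stopping times. Since $x$ stays in $K_{2\rho}$, there is no exit before $\bar t$ for small $\e$. This proves (i).

\smallskip
\emph{Step 3: $b=\infty$.} We stop the chain after $\lfloor S/\e\rfloor$ jumps or when it leaves $K_\rho$. Each waiting time has mean at most $e^{\beta B+o(\beta)}$, so with probability tending to one this happens before time $e^{\beta(B+\kappa/2)}$. Let $t(\e n)$ be the time of the $n$-th jump, with $t(0)=0$, and interpolate linearly.

Since $b_\e\to\infty$ and $\beta\e^2=o(b_\e)$, Proposition \ref{rates} now reads
\[
r_\e(x,y)=k_\e\exp\Big(\frac{b_\e}2\big(j_i(x)\cdot e+o(1)\big)\Big).
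\]
Call a jump \emph{$\delta$-bad} if its value of $j_i(x)\cdot e$ falls short of the largest available value by more than $\delta$. For fixed $\delta>0$, each jump is $\delta$-bad with conditional probability at most $Ce^{-b_\e\delta/4}\to0$. By Markov's inequality and a diagonal argument, there is $\eta_\e\to0$ such that, with probability tending to one, at most $\eta_\e/\e$ jumps are $\eta_\e$-bad. It suffices to show that any sequence of sample paths with this property has a subsequence along which $X_{t(s)}$ converges uniformly to a path as in (ii). (The parameter intervals are matched by dilations that tend to the identity.)

Let $N_{i,e}(s)$ be $\e$ times the number of jumps $x_i\to x_i+\e e$ among the first $s/\e$. Along a subsequence, the final parameters converge to some $S'>0$, and the $N_{i,e}$ converge uniformly to Lipschitz functions with derivatives $\theta_{i,e}\ge0$, where $\sum_{i,e}\theta_{i,e}=1$ on $[0,S']$. The paths converge to a curve $z$ in $K_\rho$ with $\dot z_i=\sum_e\theta_{i,e}\,e$, and either $S'=S$ or $z(S')\in\partial K_\rho$.

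Bad jumps do not contribute to the limit. The vectors of $\E$ are available together, and so are those of $-\E$. Also, the $k$-th dislocation always has an available jump of value at least $\psi(j_k)$. By continuity of the forces, for almost every $s$ the inequality $\theta_{i,e}(s)>0$ therefore implies that
\begin{equation}\label{select}
e\text{ maximises }j_i(z(s))\cdot e\text{ in its set }\pm\E,\qquad j_i(z(s))\cdot e\ge\max_k\psi(j_k(z(s))).
\end{equation}
Set $\theta_i:=\sum_e\theta_{i,e}$. For $q=4,6$, \eqref{select} gives \eqref{glide} directly. For $q=3$, each of $\E$ and $-\E$ carries the weight $\theta_i/2$, because the jumps alternate. So $\dot z_i$ is $\theta_i/2$ times the sum of a maximiser of $j_i\cdot e$ over $\co\E$ and a maximiser over $-\co\E$. This means that $\dot z_i\in\theta_i\partial\phi^\circ(j_i)$. If $\theta_i>0$, the inequality in \eqref{select} holds for both sets, so $\psi(j_i)$ is maximal. This proves (ii).
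\end{proof}

\subsection{From the Langevin dynamics to the jump process}
The following result needs only \eqref{cold}, and no assumption on $\beta\e$.

\begin{theorem}\label{coupling}
Let the initial data be well prepared for $x_0$. The processes $u$ and $X$ can be constructed on one probability space so that, with probability tending to one, $\mu(u_t)$ is $3\e$-close to $X_t$ for every $t\le\min\{t_\rho,e^{\beta(B+\kappa/2)}\}$.
\end{theorem}

\begin{proof}
Let $Z_t$ consist of $\alpha(u_t)$ and the projection of $p_t$ onto $V$. This is a Markov process. Let $\gamma_x$ be the image of $\gamma$ under the map that sends $v$ to $\alpha^x+Dv$ modulo $\Z$.

Suppose that $\alpha(u_0)=\alpha^x+Dv_0$ modulo $\Z$, and let $v_t-v_0$ be the projection of $u_t-u_0$ onto $V$. The process $v_t$ solves the harmonic equation until it leaves $C_x$, and the two-well equation until it leaves $U_{xy}$. By uniqueness in law, events determined by the path up to one of these exit times have the same probability as for the corresponding auxiliary process.

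\smallskip
\emph{Step 1: the initial layer.} Let $x=x_0^\e$. The harmonic process with the given initial data is the sum of the solution $\bar v_t$ without noise and the solution $\tilde v_t$ with zero initial data. The energy of the former does not increase. So by \eqref{chart} and well-preparedness, $|D\bar v_t|\le\sqrt{2B}-3c$ for some $c>0$. By Proposition \ref{landscape}, $g_f(x)\ge\sqrt{2B}-c$ for all $f$.

The process $\tilde v$ is the average of two stationary harmonic processes, driven by the same noise and started from opposite initial data. Calmness and the Gaussian tail bound at mesh times show that, with probability tending to one, $\la n_f,D\tilde v_t\ra\le c$ for all $f$ and all $t\le t_*$. Hence $v_t$ stays in $C_x$ up to time $t_*$ with probability tending to one. By Lemma \ref{harmonic}(iii), the law of $Z_{t_*}$ is within $o(1)$ of $\gamma_x$ in total variation. The chain $X$ jumps before $t_*$ with probability at most $\zeta$.

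\smallskip
\emph{Step 2: one block.} Let $x\in K_\rho^\e$, and let $\mathcal N(x)$ consist of $x$ and all $y\sim x$. Let $Q(x,y)$ be the transition probability of $X$ in time $h$. Start $Z$ from $\gamma_x$, and call the block $[0,h]$ \emph{regular} if $\mu(u_t)\in\{\mu_y:y\in\mathcal N(x)\}$ throughout. We claim that
\begin{equation}\label{block}
\sum_{y\in\mathcal N(x)}\big\|\PP\big(\text{regular},\ \mu(u_h)=\mu_y,\ Z_h\in\cdot\,\big)-Q(x,y)\gamma_y\big\|_{TV}\le\zeta .
\end{equation}

For $y\sim x$, let $\mathcal A_y$ be the event that $v_t\in U_{xy}$ for all $t\le h$. Each $\mathcal A_y$ implies that the block is regular. If none of them occurs, there are three possibilities:
\begin{itemize}
\item $v_0\notin C_x$. This has probability at most $\zeta$.
\item The path first leaves $C_x$, by time $h$, through a directed bond that is not a gate. By calmness and Lemma \ref{harmonic}(i), this has probability at most $e^{-\beta}+he^{-\beta(B+c_1)+o(\beta)}\le\zeta$.
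\item The path first leaves $C_x$ through the gate leading to some $y$, and leaves $U_{xy}$ by time $h$. Since $\gamma\le\pi_{xy}$, this has probability at most $\zeta$ by \eqref{double}.
\end{itemize}
So $\bigcup_y\mathcal A_y$ has probability at least $1-\zeta$. On this union, $\mu(u_h)=\mu_y$ with $y\sim x$ can only happen on $\mathcal A_y$. By \eqref{double} and $\gamma(\xi>0)\le\zeta$,
\[
\PP(\mu(u_h)=\mu_y)=\bP(\xi_0<0<\xi_h)+O(\zeta)=hr_\e(x,y)+O(\zeta).
\]
The chain jumps twice in a block with probability at most $(h\zeta)^2\le\zeta$, and likewise $Q(x,y)=hr_\e(x,y)+O(\zeta)$. Taking complements for $y=x$, we get
\begin{equation}\label{masses}
\PP(\mu(u_h)=\mu_y)=Q(x,y)+O(\zeta)\qquad\text{for all }y\in\mathcal N(x).
\end{equation}

It remains to identify the law inside each well. For $y\in\mathcal N(x)$, let $\mathcal M_y$ be the event that at time $h-t_*$ the state lies in the well of $y$ and its velocity has norm at most $e^\beta$. Let $\mathcal M'_y\subset\mathcal M_y$ be the event that it then stays in this well until time $h$. By the bound on $\bigcup_y\mathcal A_y$, by \eqref{late}, and by Markov's inequality for the velocity under $\bP$, we have $\sum_y\PP(\mathcal M_y')\ge1-\zeta$. The events $\mathcal M_y$ are disjoint, so $\PP(\mathcal M_y\setminus\mathcal M'_y)\le\zeta$.

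By the Markov property, the measure $\PP(\mathcal M'_y,\ Z_h\in\cdot\,)$ is dominated by the measure obtained by running, on $\mathcal M_y$, the harmonic process of the well of $y$ for a time $t_*$. Their masses differ by at most $\zeta$. By Lemma \ref{harmonic}(iii), the latter measure is within $e^{-\beta}$ of $\PP(\mathcal M_y)\gamma_y$. Together with \eqref{masses}, this proves \eqref{block}.

\smallskip
\emph{Step 3: iteration.} Record the configuration of $u$ at the times $t_*+nh$, until it leaves $K_\rho$, and discard the paths with an irregular block. Compare the joint law of this record and of the last state $Z$ with the joint law of the same record for $X$ and of a state drawn from $\gamma_y$, where $y$ is the last recorded position. For $n=0$ their distance in total variation is $o(1)$, by Step 1. Markov kernels do not increase this distance, so by \eqref{block} each block adds at most $\zeta$.

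We need at most $e^{\beta(B-\kappa/2)}+1$ blocks. The total error is therefore
\[
o(1)+e^{-\kappa\beta/2+o(\beta)}\to0 .
\]
Take a maximal coupling of the two records, and extend it to the full paths by their conditional laws. With probability tending to one, the records agree, all blocks are regular, and $X$ jumps at most once in each block. Then, within a block, the configuration of $u_t$ and $X_t$ are both within $\e$ of their common initial value. This proves the theorem, and with it Theorem \ref{main}.
\end{proof}

\begin{remark}
The differential inclusion of \cite{ADGP3} is
\[
\dot x_i\in\partial\big(\tfrac12\phi^2\big)^*(j_i)=\phi^\circ(j_i)\,\partial\phi^\circ(j_i).
\]
For $M=1$, and away from critical points of $W$, it is \eqref{glide} after a change of time. For $M\ge2$ the two laws prescribe the same directions, including the mixtures of glide directions that describe fine cross-slip, but in general different relative speeds. Up to subsequences, Theorem \ref{main} covers all temperatures that satisfy \eqref{cold}. In this range, a speed linear in the force comes with isotropic motion, whereas glide comes with jump rates that depend exponentially on the force. A passage between quadratic and rate-independent behaviour for prescribed jump processes is discussed in \cite{BP,H}.

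The proof uses the piecewise quadratic form of the potential in an essential way. We do not treat anharmonic potentials, temperatures independent of $\e$, or the motion after a collision.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ADGP1} R. Alicandro, L. De Luca, A. Garroni, M. Ponsiglione, Metastability and dynamics of discrete topological singularities in two dimensions: a $\Gamma$-convergence approach, \emph{Arch. Ration. Mech. Anal.} 214 (2014), 269--330.

\bibitem{ADGP2} R. Alicandro, L. De Luca, A. Garroni, M. Ponsiglione, Dynamics of discrete screw dislocations on glide directions, \emph{J. Mech. Phys. Solids} 92 (2016), 87--104.

\bibitem{ADGP3} R. Alicandro, L. De Luca, A. Garroni, M. Ponsiglione, Minimising movements for the motion of discrete screw dislocations along glide directions, \emph{Calc. Var. Partial Differential Equations} 56 (2017); arXiv:1703.04485.

\bibitem{AO} M. P. Ariza, M. Ortiz, Discrete crystal elasticity and discrete dislocations in crystals, \emph{Arch. Ration. Mech. Anal.} 178 (2005), 149--226.

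\bibitem{BBM} F. Barret, A. Bovier, S. M\'el\'eard, Uniform estimates for metastable transition times in a coupled bistable system, \emph{Electron. J. Probab.} 15 (2010), 323--345.

\bibitem{BBH} F. Bethuel, H. Brezis, F. H\'elein, \emph{Ginzburg--Landau Vortices}, Birkh\"auser, 1994.

\bibitem{BFLM} T. Blass, I. Fonseca, G. Leoni, M. Morandotti, Dynamics for systems of screw dislocations, \emph{SIAM J. Appl. Math.} 75 (2015), 393--419.

\bibitem{BP} G. A. Bonaschi, M. A. Peletier, Quadratic and rate-independent limits for a large-deviations functional, \emph{Contin. Mech. Thermodyn.} 28 (2016), 1191--1219.

\bibitem{BEGK} A. Bovier, M. Eckhoff, V. Gayrard, M. Klein, Metastability in reversible diffusion processes I, \emph{J. Eur. Math. Soc.} 6 (2004), 399--424.

\bibitem{BL} H. J. Brascamp, E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, \emph{J. Funct. Anal.} 22 (1976), 366--389.

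\bibitem{BDO} J. Braun, M. H. Duong, C. Ortner, Thermodynamic limit of the transition rate of a crystalline defect, \emph{Arch. Ration. Mech. Anal.} 238 (2020); arXiv:1810.11643.

\bibitem{CG} P. Cermelli, M. E. Gurtin, The motion of screw dislocations in crystalline materials undergoing antiplane shear: glide, cross-slip, fine cross-slip, \emph{Arch. Ration. Mech. Anal.} 148 (1999), 3--52.

\bibitem{CS} D. Chelkak, S. Smirnov, Discrete complex analysis on isoradial graphs, \emph{Adv. Math.} 228 (2011), 1590--1630; arXiv:0810.2188.

\bibitem{D} E. B. Davies, Explicit constants for Gaussian upper bounds on heat kernels, \emph{Amer. J. Math.} 109 (1987), 319--333.

\bibitem{H} T. Hudson, Upscaling a model for the thermally-driven motion of screw dislocations, \emph{Arch. Ration. Mech. Anal.} 224 (2017), 291--352; arXiv:1509.08898.

\bibitem{HJM} T. Hudson, A. Jantaraphum, P. van Meurs, Simulations of dislocation dynamics on an atomic lattice: the effect of collision rules, arXiv:2605.30682.

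\bibitem{HMP} T. Hudson, P. van Meurs, M. A. Peletier, Atomistic origins of continuum dislocation dynamics, \emph{Math. Models Methods Appl. Sci.} 30 (2020), 2557--2618.

\bibitem{HO} T. Hudson, C. Ortner, Analysis of stable screw dislocation configurations in an antiplane lattice model, \emph{SIAM J. Math. Anal.} 47 (2015), 291--320.

\bibitem{K} H. A. Kramers, Brownian motion in a field of force and the diffusion model of chemical reactions, \emph{Physica} 7 (1940), 284--304.

\bibitem{LLR} M. R. Leadbetter, G. Lindgren, H. Rootz\'en, \emph{Extremes and Related Properties of Random Sequences and Processes}, Springer, 1983.

\bibitem{LRS} S. Lee, M. Ramil, I. Seo, Eyring--Kramers law for the underdamped Langevin process, arXiv:2503.12610.

\bibitem{LZ} T. J. Lyons, W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, \emph{Ast\'erisque} 157--158 (1988), 249--271.

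\bibitem{V} G. H. Vineyard, Frequency factors and isotope effects in solid state rate processes, \emph{J. Phys. Chem. Solids} 3 (1957), 121--127.

\end{thebibliography}

\end{document}
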